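\documentclass[12pt]{amsart}

\usepackage{amsthm, amsmath, amssymb}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\PP}{P}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator*{\colim}{colim}

\title{A proof of the periodicity conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kennard conjectured that Adams' theorem on singly generated cohomology rings extends to periodic ones: the minimum period of the mod $2$ cohomology of a space is $1$, $2$, or $4$. Harper and Kennard proved this, and an analogue at odd primes, under a vanishing assumption. We prove the conjecture in full at every prime. We also prove it for cohomology that is periodic only in a sufficiently long range of degrees.
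\end{abstract}

\maketitle

\section{Introduction}

Very few polynomial rings on one generator are cohomology rings of spaces. With $\Z_p$ denoting the field of prime order $p$, the classical result is the following (see \cite{Adams60} for $p = 2$ and \cite{Liulevicius62,SY61} for odd $p$):

\begin{theorem}[Adams, Liulevicius, Shimada--Yamanoshita]\label{thm:Adams}
Suppose $H^*(X;\Z_p) \cong \Z_p[x]$, where $x$ has degree $k \geq 1$. If $p = 2$, then $k \in \{1,2,4\}$. If $p$ is odd, then $k = 2\lambda$ for a divisor $\lambda$ of $p-1$.
\end{theorem}

This article concerns a larger class of rings, in which arbitrary groups are allowed in degrees $0 < i < k$.

\begin{definition}
Let $X$ be a connected space and $k \geq 1$. A class $x \in H^k(X;\Z_p)$ \emph{induces periodicity} if multiplication by $x$ is an isomorphism $H^i(X;\Z_p) \to H^{i+k}(X;\Z_p)$ for every $i \geq 0$. We then call $k$ a \emph{period}. If these maps are isomorphisms for $0 \leq i \leq c-k$, we say that $x$ induces periodicity \emph{up to degree $c$}.
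\end{definition}

The following appears in \cite[Conjecture 6.3]{Kennard13} and \cite[Conjectures 1.5 and 1.6]{HK}.

\begin{conjecture}[Periodicity Conjecture]\label{con}
The minimum period $k$ of a periodic cohomology ring $H^*(X;\Z_p)$ satisfies the conclusion of Theorem \ref{thm:Adams}.
\end{conjecture}

Using primary operations, Kennard \cite{Kennard13} showed that $k = 2^a$ when $p = 2$ and that $k = 2\lambda p^a$ with $\lambda \mid p-1$ when $p$ is odd. Using secondary operations, Harper and Kennard \cite[Theorems 1 and 2]{HK} proved the conjecture under the assumption that $H^{k/2}(X;\Z_2) = 0$, respectively $H^{2(p-1)p^{a-1}}(X;\Z_p) = 0$. More generally, their proof applies when certain Steenrod operations vanish on $x$. Our first result removes these assumptions.

\begin{main}\label{thm:A}
The Periodicity Conjecture holds for every prime $p$ and every connected space $X$.
\end{main}

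No assumption is made on the fundamental group, and the cohomology need not be of finite type. For the rest of the article, put
\[ d = 4 \ \text{ if } p = 2, \qquad d = 2(p-1) \ \text{ if $p$ is odd}.\]
We deduce Theorem \ref{thm:A} from a result that requires only surjectivity, and requires it only for $i \geq 1$.

\begin{main}\label{thm:B}
Let $X$ be a space, and let $x \in H^k(X;\Z_p)$ with $k \geq 1$. If every class of degree greater than $k$ is a multiple of $x$, then there exist $y \in H^d(X;\Z_p)$ and $r, r' \geq 1$ such that $x^r = y^{r'}$.
\end{main}

The hypothesis is sharp. At every prime, the statement becomes false if ``greater than $k$'' is replaced by ``greater than $k+1$'' (see Section \ref{sec:examples}).

Interest in the conjecture comes from positive sectional curvature, where Wilking's work \cite{Wilking03} produces closed manifolds with periodic cohomology. Bounds on the rational period have been used in a series of results on Hopf's conjecture for metrics with torus symmetry \cite{Kennard13,KWW,Nienhaus}; see \cite{NW} for the most recent step. Periodicity that starts in degree one, as in Theorem \ref{thm:B}, is treated with primary operations in \cite{KMN}. For manifolds, periodicity holds only in a finite range, and we prove the following:

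\begin{main}\label{thm:C}
For every prime $p$ and every $k \geq 1$, there is an integer $c(p,k)$ with the following property. If $X$ is connected and $x \in H^k(X;\Z_p)$ induces periodicity up to degree $c \geq c(p,k)$, then $x$ is a scalar multiple of a power of a class of degree $\gcd(k,d)$, and this class also induces periodicity up to degree $c$.
\end{main}

The proof gives no value for $c(p,k)$. In particular, we do not prove the sharp range proposed in \cite[Conjecture 6.1]{HK}.

Our proofs do not use secondary operations. We replace $X$ by a component of the space of maps $B\Z_p \to X$ and study the Borel construction for the action of $B\Z_p$ on this component. This strategy is due to Dwyer, Miller, and Wilkerson \cite{DMW}, and Aguad\'e, Broto, and Notbohm \cite{ABN94,ABN97} applied it to the rings $\Z_p[x] \otimes \Lambda(y)$. In those settings the cohomology of the Borel construction can be computed, whereas here it cannot. Instead, we show that one particular class in it is nilpotent, and we show by a degree count that this is incompatible with a large period.

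Section \ref{sec:Lannes} collects the results that we quote. Section \ref{sec:general} reduces Theorems \ref{thm:A} and \ref{thm:B} to one lemma, which is proved in Sections \ref{sec:mapping} and \ref{sec:calculations}. Section \ref{sec:truncated} contains the proof of Theorem \ref{thm:C}.

\section{Lannes' theory and the singly generated case}\label{sec:Lannes}

From now on, coefficients are in $\Z_p$, and classes are homogeneous. We write $\PP^i$ for the reduced powers, with $\PP^i = \Sq^i$ when $p = 2$. A \emph{morphism} is a map of unstable algebras over the Steenrod algebra. The letter $V$ denotes a finite elementary abelian $p$-group, $C$ denotes the additive group of $\Z_p$, and $S = H^*(BC)$. Thus $S = \Z_2[t]$ with $|t| = 1$ if $p = 2$, and $S = \Lambda(s) \otimes \Z_p[t]$ with $|s| = 1$ and $t = \beta s$ if $p$ is odd. The coproduct of $S$ is $\Delta$. The \emph{coefficients} of an element of $A \otimes S$ are the elements of $A$ that appear when it is expanded in the monomial basis of $S$.

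A Kan complex is \emph{$p$-finite} if it has finitely many components, and each has finitely many non-trivial homotopy groups, all of which are finite $p$-groups. We call an unstable algebra \emph{pro-realizable} if it is isomorphic to $\colim_\alpha H^*(X_\alpha)$ for an inverse system of $p$-finite Kan complexes indexed by a directed set. We use the following known results.

\begin{enumerate}
\item[(F1)] The cohomology of any space is pro-realizable (Morel \cite{Morel96}).

\item[(F2)] Lannes' functor $T$ is left adjoint to $- \otimes S$, both on unstable modules and on unstable algebras. Consequently it commutes with directed colimits, and $TH$ is spanned by the coefficients of the image of the unit $H \to TH \otimes S$. If $X$ is $p$-finite, then so is $\Map(BC,X)$, the evaluation map induces an isomorphism $TH^*(X) \cong H^*(\Map(BC,X))$, and homotopy classes of maps $BV \to X$ correspond bijectively to morphisms $H^*(X) \to H^*(BV)$ (see \cite{Lannes92,Morel96}).

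\item[(F3)] A class in an unstable algebra is nilpotent if it is killed by all morphisms to all of the algebras $H^*(BV)$. Moreover, no non-zero Steenrod submodule of $H^*(BV)$ consists of nilpotent elements (see \cite{LS89,HLS93,Schwartz94}).

\item[(F4)] Let $b$ be a non-zero homogeneous element of positive degree in the polynomial ring $H^*(BV)/\sqrt{0}$. If $b$ divides $\PP^i b$ for all $i$, then $b$ is a product of linear forms (Serre \cite{Serre65}).

\item[(F5)] Let a connected simplicial group $G$ act on a simplicial set $Y$, with Borel construction $Y_{hG}$. There is an isomorphism $H^*(Y_{hG}) \cong \Ext_{C_*(G)}(\Z_p, C^*(Y))$, natural in $Y$, where $\Ext$ is taken in differential graded modules. When $Y$ is a point, it is an isomorphism of rings (see \cite{Moore60,FHT95}).
\end{enumerate}

If $H = \colim H^*(X_\alpha)$, then a ring homomorphism $H^0 \to \Z_p$ selects a component of each $X_\alpha$, and the colimit of the cohomology rings of these components is $H \otimes_{H^0} \Z_p$. So this quotient of $H$ is again pro-realizable.

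As motivation, we sketch how these tools apply when $H^*(X;\Z_2) = \Z_2[x]$ and $|x| = 2^a$. After completion, there is a map $BC \to X$ that pulls $x$ back to $t^{2^a}$. Its component $Y$ in the mapping space has the same cohomology as $X$, and the group $G = BC$ acts on $Y$. One finds that $H^*(Y_{hG})$ is polynomial on the images of the first $a$ generators
\[u_0, \quad u_1 = \Sq^1 u_0, \quad u_2 = \Sq^2 u_1, \quad \ldots\]
of $H^*(BG) = H^*(K(\Z_2,2))$. On the other hand, group theory shows that $u_2 + u_0u_1$ becomes nilpotent in $H^*(Y_{hG})$. Hence $a \leq 2$. The nilpotence statement carries over to the general case (Lemma \ref{lem:nilpotent}). The computation of $H^*(Y_{hG})$ does not, and Section \ref{sec:calculations} replaces it.

\section{Results on the general case}\label{sec:general}

In Sections \ref{sec:general}--\ref{sec:calculations}, $H = \colim H^*(X_\alpha)$ is a pro-realizable algebra, and $x \in H^k$ is a class of positive degree such that
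\begin{equation}\label{eqn:onto}
H^{i+k} = xH^i \quad \text{for all } i \geq 1.
\end{equation}
We prove Theorems \ref{thm:A} and \ref{thm:B} for such algebras, which suffices by (F1). If $p$ and $k$ are both odd, then $x^2 = 0$. In this case $x$ does not induce periodicity, and Theorem \ref{thm:B} holds with $y = 0$. We therefore assume that $k$ is even when $p$ is odd.

The first two lemmas use only primary operations. The first is a simple case of the theory in \cite{AW80,HLS93}.

\begin{lemma}\label{lem:rankone}
Every morphism $\phi: H \to H^*(BV)$ has the form $\ell^* f$ for a linear map $\ell: V \to C$ and a morphism $f: H \to S$.
\end{lemma}

\begin{proof}
Let $B$ be the image of $H$ in the polynomial ring $H^*(BV)/\sqrt 0$. By \eqref{eqn:onto}, the dimensions of the spaces $B^i$ are bounded. If $b, b' \in B^i$ were linearly independent, then so would be the $n+1$ products $b^j (b')^{n-j}$, for every $n$. Hence $\dim B^i \leq 1$ for all $i$. In particular, any two non-zero classes of positive degree in $B$ have proportional powers.

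Suppose $b$ is such a class. By unique factorization, $b$ divides each $\PP^i b$, so $b = \prod_j \ell_j$ is a product of linear forms by (F4). The polynomial
\[\sum_i \PP^i(b)\, u^i = b \prod_j \big(1 + \ell_j^{\,p-1} u\big)\]
in the variable $u$ has coefficients in $B$. Hence each $\ell_j$ is algebraic over $B$. Since $B$ has transcendence degree one, the $\ell_j$ are all proportional to one linear form $\ell$, and $B \subseteq \Z_p[\ell]$. Regard $\ell$ as a map $V \to C$, and choose a section $\iota: C \to V$. If there is no such class $b$, take $\ell = 0$ and $\iota = 0$.

Put $f = \iota^* \phi$. The map $\phi - \ell^* f$ commutes with the Steenrod operations and takes nilpotent values, so it vanishes by (F3).
\end{proof}

\begin{lemma}\label{lem:image}
Let $f: H \to S$ be a morphism with $f(x) \neq 0$. Then $f(H) \cap \Z_p[t] = \Z_p[t^{\lambda p^a}]$ for some $\lambda \mid p-1$ and $a \geq 0$. If $a \geq 1$, then $f(H) = \Z_p[t^{\lambda p^a}]$.
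\end{lemma}

\begin{proof}
The set of $n \geq 1$ with $t^n \in f(H)$ is closed under addition and contains $k/|t|$. By \eqref{eqn:onto}, it is closed under subtracting $k/|t|$ whenever the result is positive. It therefore consists of all positive multiples of one integer, which we write as $\lambda p^a$ with $p \nmid \lambda$. Since $\PP^{p^a}(t^{\lambda p^a}) = \lambda t^{(\lambda + p-1)p^a}$, we have $\lambda \mid p-1$.

Suppose that $p$ is odd, $a \geq 1$, and $st^n \in f(H)$. Applying $\beta$ shows that $p \mid n+1$. Then $\beta \PP^1(st^n) = -t^{n+p}$ lies in $f(H)$, so $p \mid n$, a contradiction.
\end{proof}

Realizability enters through the following lemma, whose proof occupies the next two sections.

\begin{lemma}\label{lem:main}
In Lemma \ref{lem:image}, we have $a \leq 2$ if $p = 2$ and $a = 0$ if $p$ is odd. In particular, $f$ is non-zero on $H^d$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:B}]
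Let $\mathcal F$ be the set of morphisms $f: H \to S$ with $f(x) \neq 0$. It is a closed subset of a product of finite sets, with one factor for each class in $H$, so it is compact. By Lemma \ref{lem:main}, the open sets $\{f : f(y) \neq 0\}$ with $y \in H^d$ cover $\mathcal F$. Choose $y_1, \ldots, y_m \in H^d$ giving a finite subcover, and put
\[e_j = y_j^{k(p-1)} x^{-d(p-1)} \in H[x^{-1}]^0.\]
Each $f \in \mathcal F$ extends to a map $H[x^{-1}] \to S[t^{-1}]$. We have $f(e_j) = 1$ if $f(y_j) \neq 0$, and $f(e_j) = 0$ otherwise. By \eqref{eqn:onto}, the map $H \to H[x^{-1}]$ is onto in positive degrees, so some $y \in H^d$ maps to
\[\sum_{j} y_j \prod_{i<j} (1 - e_i).\]
Then $f(y) \neq 0$ for every $f \in \mathcal F$, and so every such $f$ kills the class
\[y^{k(p-1)} - x^{d(p-1)}.\]
A morphism $f: H \to S$ with $f(x) = 0$ also kills this class. Indeed, its image vanishes above degree $k$, so $f(y) \in \Z_p[t]$ is nilpotent and hence zero. By Lemma \ref{lem:rankone} and (F3), the displayed class is nilpotent. Raising it to a large power of $p$ completes the proof.
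\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
If $x$ induces periodicity, then $H$ is the part of $H[x^{-1}]$ in non-negative degrees. The class $y$ of Theorem \ref{thm:B} is a unit of $H[x^{-1}]$. A suitable product $x^iy^j$ with $i,j \in \Z$ is then a unit of degree $\gcd(k,d)$. It lies in $H$ and induces periodicity. Hence the minimum period divides $d$, and it is even when $p$ is odd.
\end{proof}

\section{The mapping space}\label{sec:mapping}

We now begin the proof of Lemma \ref{lem:main}. Fix $f: H \to S$ with $f(x) \neq 0$, and suppose for a contradiction that $a \geq 3$ if $p = 2$, or that $a \geq 1$ if $p$ is odd. Put $h = p^a$, so that $f(H) = \Z_p[t^{\lambda h}]$.

Let $Y_\alpha$ be the component of $\Map(BC, X_\alpha)$ determined by $f$, and put
\[K = \colim H^*(Y_\alpha).\]
By (F2), $K$ is a quotient of $TH$, and $K^0 = \Z_p$. The simplicial abelian group $G = BC$ acts on each $Y_\alpha$ by translation in the source. This action, evaluation at the base point, and the inclusion of an orbit induce morphisms
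\[\psi: K \to K \otimes S, \qquad \epsilon: H \to K, \qquad \rho: K \to S,\]
respectively. Here $\psi$ is a coaction, and $\rho$ is $\psi$ followed by the augmentation of $K$. The composite $\psi\epsilon$ is induced by the evaluation maps $Y_\alpha \times BC \to X_\alpha$. Therefore
\begin{equation}\label{eqn:rho}
\rho\epsilon = f, \qquad (\rho \otimes 1)\psi = \Delta\rho,
\end{equation}
and (F2) gives
\begin{equation}\label{eqn:span}
\text{$K$ is spanned by the coefficients of the elements of $\psi\epsilon(H)$.}
\end{equation}

Let $W \subseteq \Z_p^\times$ be the subgroup of order $\lambda$, which is trivial if $p = 2$. It acts on $C$ and fixes $f$, so $G \rtimes W$ acts on each $Y_\alpha$. A class or cochain $y$ has \emph{weight} $j$ if $w^*y = w^j y$ for all $w \in W$. Weights are defined modulo $\lambda$, and every representation of $W$ over $\Z_p$ is the direct sum of its weight spaces. The classes $t^{p^j}$ have weight one, the elements of $\epsilon(H)$ have weight zero, and $\psi$ and $\rho$ preserve weights.

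\begin{lemma}\label{lem:rho}
The image of $\rho$ is $\Z_p[t^h]$, and every class in its kernel is nilpotent.
\end{lemma}

\begin{proof}
By \eqref{eqn:rho} and \eqref{eqn:span}, the algebra $\rho(K)$ is spanned by the coefficients of the elements $\Delta(t^{i\lambda h}) = (t^h \otimes 1 + 1 \otimes t^h)^{i\lambda}$. These coefficients lie in $\Z_p[t^h]$ and include $\lambda t^h$. This proves the first claim.

Let $\phi: K \to H^*(BV)$ be a morphism. By Lemma \ref{lem:rankone}, we have $(\phi \otimes 1)\psi\epsilon = \ell^* g$ for some $\ell: V \times C \to C$ and $g: H \to S$. Restricting to $C$ gives $f = (\ell|_C)^* g$, so $\ell|_C \neq 0$. After rescaling, we may assume that $\ell(v,c) = \ell_0(v) + c$ and $g = f$. Then
\[(\phi \otimes 1)\psi\epsilon = (\ell_0^* \otimes 1)\Delta f = (\ell_0^*\rho \otimes 1)\psi\epsilon,\]
so $\phi = \ell_0^*\rho$ by \eqref{eqn:span}. Thus every $\phi$ kills $\ker \rho$, and (F3) applies.
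\end{proof}

Choose $z \in K$ of weight one with $\rho(z) = t^h$. Then
\begin{equation}\label{eqn:monic}
\psi(z) = 1 \otimes t^h + (\text{terms of lower degree in } S).
\end{equation}
As in the arguments of Duflot \cite{Duflot81} and Broto--Henn \cite{BH93}, this shows that $\psi(z)$ is not a zero divisor. Since $\psi$ is injective, neither is $z$.

\begin{lemma}\label{lem:zeta}
For large $n$, the class $\zeta = z^{p^n}$ has the following properties.
\begin{enumerate}
\item $\psi(\zeta) = \zeta \otimes 1 + 1 \otimes t^{hp^n}$.
\item The subalgebra $\Z_p[\zeta]$ is closed under the Steenrod operations.
\item $\zeta^\lambda \in \epsilon(H)$, and $\epsilon(x)^{p^n}$ is a non-zero scalar multiple of a positive power of $\zeta^\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $x_0 \in H$ with $f(x_0) = t^{\lambda h}$, write $f(x) = \mu t^{m\lambda h}$, and let $\PP = \sum \PP^i$. The elements
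\[\psi(z) - z \otimes 1 - 1 \otimes t^h, \qquad \PP(z) - z - z^p, \qquad \epsilon(x_0) - z^\lambda, \qquad \epsilon(x) - \mu z^{m\lambda}\]
lie in $(\ker\rho) \otimes S$ or in $\ker \rho$, so they are nilpotent. Raise them to the power $p^n$, and note that $\beta\zeta = 0$ for $n \geq 1$.
\end{proof}

We fix such an $n$. The next step is to transfer the hypothesis \eqref{eqn:onto} from $H$ to $K$. We do this by a localization argument in the spirit of Dwyer and Wilkerson \cite{DW88,DW91}, and we include the details because our algebras need not be Noetherian. Let $\hat S = S[t^{-1}]$, with the Steenrod action determined by the Cartan formula.

\begin{lemma}\label{lem:submodule}
Let $F$ be an unstable module that vanishes in large degrees. Every graded $\hat S$-submodule $L \subseteq F \otimes \hat S$ that is closed under the Steenrod operations has the form $F' \otimes \hat S$.
\end{lemma}

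\begin{proof}
The set $F' = \{u \in F : u \otimes 1 \in L\}$ is a Steenrod submodule. Passing to $F/F'$, we may assume that $F' = 0$, and we must show that $L = 0$.

If not, choose $j$ maximal such that $L \cap (F^{\geq j} \otimes \hat S) \neq 0$. A non-zero class in this intersection has the form $u \otimes b + \cdots$, where $0 \neq u \in F^j$, $b$ is a monomial, and the remaining terms lie in $F^{>j} \otimes \hat S$. Apply $\beta$ if $b$ involves $s$, and then multiply by a power of $t$. We obtain a class
\[m = u \otimes 1 + \sum_{i > j} u_i \otimes b_i \in L,\]
where $u_i \in F^i$ and $b_i$ is the monomial of degree $j - i < 0$. For $r > 0$, the class $\PP^r m$ lies in $L \cap (F^{>j} \otimes \hat S) = 0$.

Since $F' = 0$, some $u_i$ is non-zero. Take the least such $i$. For large $r$ we have $\PP^r u = 0$, so the component of $\PP^r m$ in $F^i \otimes \hat S$ is $u_i \otimes \PP^r b_i$. Now $b_i$ is $t^{-l}$ or $st^{-l}$ with $l \geq 1$, and $\PP^r b_i = \binom{-l}{r} t^{r(p-1)} b_i$. This is non-zero for infinitely many $r$, because the power series $(1+t)^{-l}$ is not a polynomial. This is a contradiction.
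\end{proof}

\begin{lemma}\label{lem:divisible}
Let $j \geq 1$. Every class in $K$ of weight $j$ and degree greater than $j|z|$ is divisible by $z$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:zeta}(2), $F = K/\zeta K$ is an unstable algebra. Let $\bar\psi: K \to F \otimes S$ be the reduction of $\psi$. By \eqref{eqn:onto}, $H$ is generated as a module over $\Z_p[x^{p^n}]$ by classes of degree at most $kp^n$. By Lemma \ref{lem:zeta}, $\bar\psi\epsilon(x^{p^n})$ lies in $1 \otimes \Z_p[t]$. Hence \eqref{eqn:span} shows that $F$ vanishes above degree $kp^n$.

Lemma \ref{lem:submodule} therefore applies to the $\hat S$-submodule of $F \otimes \hat S$ generated by $\bar\psi\epsilon(H)$. By \eqref{eqn:span} again, this submodule is all of $F \otimes \hat S$.

The map $y \otimes b \mapsto \psi(y)(1 \otimes b)$ is a ring automorphism of $K \otimes S$, since $\psi(y) - y \otimes 1$ involves only classes in $K$ of degree less than $|y|$. It sends $\zeta \otimes 1 - 1 \otimes t^{hp^n}$ to $\zeta \otimes 1$. It therefore induces an $\hat S$-linear isomorphism
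\[K \otimes_{\Z_p[\zeta]} \hat S \longrightarrow F \otimes \hat S, \qquad y \otimes 1 \longmapsto \bar\psi(y),\]
where $\zeta$ acts on $\hat S$ as $t^{hp^n}$. Thus $\epsilon(H)$ generates the left-hand side over $\hat S$. Since $\hat S$ is free over $\Z_p[\zeta^{\pm 1}]$, it follows that
\[K[z^{-1}] = \sum_{i \in \Z} \zeta^i \epsilon(H).\]
The class $\zeta$ has weight one, so the weight zero part of this ring is $\sum_i \zeta^{i\lambda}\epsilon(H)$. By Lemma \ref{lem:zeta}(3), this equals $\epsilon(H)[\epsilon(x)^{-1}]$, and by \eqref{eqn:onto} it agrees with $\epsilon(H)$ in positive degrees.

If $y \in K$ is as in the statement, then $yz^{-j}$ has weight zero and positive degree. Hence $yz^{-j} \in \epsilon(H) \subseteq K$.
\end{proof}

We turn to the Borel constructions $Z_\alpha = (Y_\alpha)_{hG}$. These fiber over $BG = K(C,2)$ with fiber $Y_\alpha$, so they are $p$-finite up to weak equivalence. Let $\kappa: BV_0 \to BG$ classify the central extension
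\[C \to Q_8 \to V_0 = C^2 \ \text{ if } p = 2, \qquad C \to \Z/p^2 \to V_0 = C \ \text{ if $p$ is odd}.\]

\begin{lemma}\label{lem:nilpotent}
There is an $\alpha$ such that every class $b \in H^*(BG)$ with $\kappa^* b = 0$ has nilpotent image in $H^*(Z_\alpha)$.
\end{lemma}

\begin{proof}
Choose $\alpha$ so that $\zeta$ is represented by a class in $H^*(Y_\alpha)$ that already satisfies Lemma \ref{lem:zeta}(1). By (F2) and (F3), it suffices to show that every composite $BV \to Z_\alpha \to BG$ factors through $\kappa$ up to homotopy.

Such a composite classifies a central extension $C \to \tilde V \to V$. The pullback to $BV$ of the principal $G$-bundle $EG \times Y_\alpha \to Z_\alpha$ is equivalent to $B\tilde V \to BV$, with $G$ acting through the multiplication $\mu: \tilde V \times C \to \tilde V$. Pulling back $\zeta$, we obtain a class $\zeta' \in H^*(B\tilde V)$ with
\[\mu^*\zeta' = \zeta' \otimes 1 + 1 \otimes t^{hp^n}.\]
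For $g \in \tilde V$ with $g^p = 1$, the pullback of $\zeta'$ along the homomorphism $C \to \tilde V$ sending $1$ to $g$ equals $\nu(g)t^{hp^n}$ for some $\nu(g) \in \Z_p$. The function $\nu$ is invariant under conjugation. The formula for $\mu^*\zeta'$ shows that $\nu(gc) = \nu(g) + c$ for $c \in C$. Since all conjugates of $g$ lie in $gC$, it follows that $g$ is central.

The solutions of $g^p = 1$ thus form a central elementary abelian subgroup, which we write as $C \times U$. All $p$-th powers in $\tilde V$ lie in $C$, so $C$ is the only subgroup of order $p$ in $\tilde V/U$. Hence $\tilde V/U$ is cyclic or generalized quaternion. Its quotient by $C$ is elementary abelian, so it is $C$, $\Z/p^2$, or $Q_8$. In each case it embeds in the group used to define $\kappa$ by a map that is the identity on $C$. The extension $\tilde V$ is therefore a pullback of the one classified by $\kappa$.
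\end{proof}

\section{Calculations}\label{sec:calculations}

In this section we derive a contradiction from Lemmas \ref{lem:rho}, \ref{lem:divisible}, and \ref{lem:nilpotent}. As in the theory of rank varieties, we restrict from the homology of $G$ to a subalgebra over which explicit computation is possible.

The Pontryagin ring $\Gamma = H_*(G)$ is dual to $S$. Let $\gamma_i$ be dual to $t^i$, so that $\gamma_i\gamma_j = \binom{i+j}{i}\gamma_{i+j}$. Then $\Gamma$ is the tensor product of the algebras $\Z_p[\gamma_{p^j}]/(\gamma_{p^j}^p)$ for $j \geq 0$ and, if $p$ is odd, an exterior algebra on a class $\sigma$ of degree one. Write
\[\Gamma = \Gamma_- \otimes \Gamma_0 \otimes \Gamma_+,\]
where $\Gamma_0$ is generated by $\tau = \gamma_{h/p}$, the algebra $\Gamma_+$ is generated by the $\gamma_{p^j}$ with $j \geq a$, and $\Gamma_-$ is generated by the remaining generators. The classes $\gamma_{ih}$ with $i \geq 0$ form a basis of $\Gamma_+$. Put $q = |\tau|$, and note that $|z| = pq$.

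Under the shuffle product, the normalized chains $C_*(G)$ form a graded commutative differential algebra in which every element of positive degree has vanishing $p$-th power. Represent the generators of $\Gamma$ by cycles that are eigenvectors for $W$. This choice defines a $W$-equivariant quasi-isomorphism of differential algebras $\Gamma \to C_*(G)$. By (F5),
\[H^*(BG) \cong \Ext_\Gamma(\Z_p,\Z_p), \qquad H^*(Z_\alpha) \cong \Ext_\Gamma(\Z_p, C^*(Y_\alpha)).\]

The complex $E = \colim C^*(Y_\alpha)$ is a differential $\Gamma$-module with cohomology $K$. The element $\gamma_i$ lowers degrees by $i|t|$ and weights by $i$. For $y \in K$, the class $\gamma_i y$ is the coefficient of $t^i$ in $\psi(y)$. The constant cochain $1$ defines a map of $\Gamma$-modules $\Z_p \to E$.

The ring $\Ext_\Gamma(\Z_p,\Z_p)$ is the tensor product of the corresponding rings for the factors of $\Gamma$. The periodic resolution of $\Z_p$ over $\Gamma_0 = \Z_p[\tau]/(\tau^p)$ gives a non-nilpotent class $v \in \Ext_{\Gamma_0}(\Z_p,\Z_p)$ of homological degree two and total degree $pq + 2$. We regard $v$ also as a class in the $\Ext$ rings of $\Gamma$ and of $\Gamma' = \Gamma_0 \otimes \Gamma_+$.

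\begin{lemma}\label{lem:vN}
For some $N \geq 1$, the class $v^N$ maps to zero in $\Ext_{\Gamma'}(\Z_p, E)$.
\end{lemma}

\begin{proof}
We claim that there is a class $b_0 \in H^*(BG)$ of positive degree that lies in the tensor factor $\Ext_{\Gamma_-}(\Z_p,\Z_p)$ and satisfies $\kappa^* b_0 = \kappa^* v$.

Suppose $p$ is odd. Since $\sigma \in \Gamma_-$, this factor contains a generator of $H^2(BG)$, and $\kappa^*$ sends that generator to a non-zero multiple of $t$. The class $\kappa^* v$ has even degree, so it is a multiple of a power of $t$. The claim follows.

Suppose $p = 2$. Since $a \geq 3$, both $\gamma_1$ and $\gamma_2$ lie in $\Gamma_-$. Hence this factor contains the generators $u_0$ and $u_1 = \Sq^1 u_0$ of the one-dimensional groups $H^2(BG)$ and $H^3(BG)$. In $H^*(BV_0) = \Z_2[t_1,t_2]$, we have
\[\kappa^* u_0 = t_1^2 + t_1t_2 + t_2^2, \qquad \kappa^* u_1 = t_1^2t_2 + t_1t_2^2.\]
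The algebra generated by these two classes is closed under the Steenrod squares. Since $u_0$ generates $H^*(BG)$ as an unstable algebra, it is the whole image of $\kappa^*$. The claim again follows.

By Lemma \ref{lem:nilpotent}, some power $(v - b_0)^N$ maps to zero in $\Ext_\Gamma(\Z_p, C^*(Y_\alpha))$ and hence in $\Ext_\Gamma(\Z_p,E)$. Restriction to $\Gamma'$ kills $b_0$, so it sends $(v-b_0)^N$ to $v^N$.
\end{proof}

Next we dispose of the factor $\Gamma_+$. Let
\[J = \{y \in K : \gamma_{ih}y = 0 \text{ for all } i \geq 1\}.\]

\begin{lemma}\label{lem:cofree}
We have $J \cap zK = 0$, and $K \cong \Hom(\Gamma_+, J)$ as a $\Gamma_+$-module. In particular, the higher $\Ext$ groups of the graded module $K$ over $\Gamma_+$, with first argument $\Z_p$, vanish.
\end{lemma}

\begin{proof}
The map $y \mapsto \sum_i (\gamma_i y)t^i$ is an injective ring homomorphism $K \to K[t]$. By the \emph{order} and the \emph{leading coefficient} of a non-zero class $y$, we mean the degree in $t$ and the leading coefficient of this polynomial. By \eqref{eqn:monic}, multiplication by $z$ raises the order by $h$ and preserves the leading coefficient.

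By Lucas' theorem, $\gamma_r\gamma_{ih} = \gamma_{ih+r}$ for $0 \leq r < h$. It follows that the non-zero classes in $J$ are exactly the classes of order less than $h$, so $J \cap zK = 0$. It also follows that, if $y$ has order $ih + r$ with $0 \leq r < h$, then $\gamma_{ih}y$ is a class in $J$ of order $r$ with the same leading coefficient as $y$.

Choose a graded linear retraction $\pi: K \to J$, and define a $\Gamma_+$-linear map
\[\Theta: K \to \Hom(\Gamma_+, J), \qquad \Theta(y)(\gamma) = \pi(\gamma y).\]
It is injective by the last observation. For a non-zero class $y \in J$, the map $\Theta(z^i y)$ vanishes on $\gamma_{i'h}$ for $i' > i$. Its value on $\gamma_{ih}$ has the same order and leading coefficient as $y$. Induction on $i$, and for fixed $i$ on the order, shows that $\Theta$ is surjective.
\end{proof}

Let $Q$ be the bar resolution of $\Z_p$ over $\Gamma_+$, and let $E' = \Hom_{\Gamma_+}(Q,E)$, with total differential $\delta$. This is a differential $\Gamma_0$-module with a compatible action of $W$. It vanishes in negative degrees and contains the cocycle $1$. The filtration by resolution degree is finite in each total degree, and the associated spectral sequence collapses by Lemma \ref{lem:cofree}. Thus the natural map $E' \to E$ identifies $H^*(E')$ with $J$. Lemmas \ref{lem:divisible} and \ref{lem:cofree} now give, for every $j \geq 1$,
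\begin{equation}\label{eqn:vanishing}
\text{the weight $j$ part of $H^*(E')$ vanishes in degrees greater than $jpq$.}
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:main}]
Tensoring $Q$ with the periodic resolution over $\Gamma_0$, we see that $\Ext_{\Gamma'}(\Z_p,E)$ is the cohomology of the complex $\bigoplus_{i \geq 0} E'\theta_i$ with differential
\[
\partial(m\theta_i) = (\delta m)\theta_i \pm
\begin{cases}
(\tau m)\theta_{i+1} & \text{for even } i,\\
(\tau^{p-1} m)\theta_{i+1} & \text{for odd } i.
\end{cases}
\]
Here the $\theta_i$ are symbols of degrees
\[|\theta_{2j}| = j(pq+2), \qquad |\theta_{2j+1}| = j(pq+2) + q + 1.\]
Give $\theta_{2j-1}$ and $\theta_{2j}$ weight $j$. The operator $\tau$ lowers weights by $p^{a-1} \equiv 1 \bmod \lambda$, and $\tau^{p-1}$ preserves them. Hence $\partial$ preserves weights.

Up to a non-zero scalar, the image of $v^N$ is represented by $1 \cdot \theta_{2N}$. By Lemma \ref{lem:vN},
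\[1 \cdot \theta_{2N} = \partial\Big(\sum_{i < 2N} m_i\theta_i\Big),\]
where the sum has weight $N$. Terms with $i \geq 2N$ do not occur, since $E'$ vanishes in negative degrees. Choose such an expression so that the least index $i$ with $m_i \neq 0$ is as large as possible. Comparing coefficients of $\theta_i$ gives $\delta m_i = 0$.

Suppose that $i \leq 2N-2$. Then $i$ is $2N - 2j$ or $2N - 2j - 1$ for some $j \geq 1$. In either case, $m_i$ has weight $j$ and degree
\[|m_i| \geq j(pq+2) - 1 > jpq.\]
By \eqref{eqn:vanishing}, $m_i = \delta m'$ for some $m'$ of weight $j$. Subtracting $\partial(m'\theta_i)$ from the sum contradicts our choice of the expression.

Hence $i = 2N-1$, and $m_i$ is a cocycle with $\tau^{p-1}m_i = \pm 1$. Let $y \in K$ be its class. Since $\tau^{p-1}$ is a non-zero multiple of $\gamma_{h - h/p}$, the class $\gamma_{h-h/p}\,y \in K^0$ is non-zero. This says that $\rho(y)$ is a non-zero multiple of $t^{h - h/p}$. But $\rho(K) = \Z_p[t^h]$ by Lemma \ref{lem:rho}. This contradiction proves Lemma \ref{lem:main}, and with it Theorems \ref{thm:A} and \ref{thm:B}.
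\end{proof}

\section{Truncated and manifold cases}\label{sec:truncated}

Because Theorem \ref{thm:A} was proved for all pro-realizable algebras, it applies to ultraproducts of cohomology rings. This gives the truncated statement.

\begin{proof}[Proof of Theorem \ref{thm:C}]
Put $g = \gcd(k,d)$. If no constant works for the first claim, then for each $n \geq 1$ there are a connected space $X_n$ and a class $x_n \in H^k(X_n)$ such that $x_n$ induces periodicity up to degree $n$ and is not a scalar multiple of a power of a class of degree $g$.

Let $X = \coprod_n X_n$, so that $H^i(X) = \prod_n H^i(X_n)$. A non-principal ultrafilter $\mathcal U$ on the positive integers determines a ring homomorphism $H^0(X) \to \Z_p$. The algebra $H = H^*(X) \otimes_{H^0(X)} \Z_p$ is pro-realizable, as noted in Section \ref{sec:Lannes}. It is the quotient of $H^*(X)$ by the sequences that vanish on some set in $\mathcal U$. Hence $H^0 = \Z_p$, and the class $x$ of the sequence $(x_n)$ induces periodicity on $H$.

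By the proof of Theorem \ref{thm:A}, some $y \in H^g$ induces periodicity. Since $H^k$ is one-dimensional, $x = \mu y^{k/g}$ for some scalar $\mu$. If $(y_n)$ represents $y$, then $x_n = \mu y_n^{k/g}$ for all $n$ in some set in $\mathcal U$. This is a contradiction.

For the second claim, enlarge $c(p,k)$ so that it is at least $3k$, and suppose that $x = \mu y^{k/g}$ induces periodicity up to degree $c$. Multiplication by $y$ is a map $H^i(X) \to H^{i+g}(X)$ that commutes with multiplication by $x$. In the range $0 \leq i \leq c-g$, its injectivity and surjectivity therefore depend only on $i$ modulo $k$. Since $y$ divides $x$, the map is injective for $0 \leq i < k$ and surjective for $k \leq i + g < 2k$. So it is bijective throughout the range.
\end{proof}

We record the consequence for the highly connected inclusions that arise in positive curvature.

\begin{corollary}
Let $N^{n-k} \subseteq M^n$ be an $(n-k)$-connected inclusion of closed, connected, oriented manifolds, where $k \geq 1$ and $n > \max\{c(p,k), 2k\}$. Then either $M$ is a $\Z_p$-homology sphere, or a class of degree $\gcd(k,d)$ induces periodicity on $H^*(M;\Z_p)$ up to degree $n-1$.
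\end{corollary}

\begin{proof}
Let $x \in H^k(M)$ be Poincar\'e dual to $N$. By Wilking's periodicity lemma \cite{Wilking03}, multiplication by $x$ on $H^i(M)$ is surjective onto $H^{i+k}(M)$ for $0 \leq i < n-k$ and injective for $0 < i \leq n-k$. If $x = 0$, then $M$ is a $\Z_p$-homology sphere. Otherwise $x$ induces periodicity up to degree $n-1$, and Theorem \ref{thm:C} applies.
\end{proof}

In particular, for fixed codimension and large dimension, the four-periodicity that is known rationally \cite{Kennard13,Nienhaus} holds with coefficients in $\Z_2$. Some lower bound on $n$ is needed, as the inclusion of $S^8$ in the Cayley plane shows. It remains an open problem to find an explicit value of $c(p,k)$.

\section{Examples}\label{sec:examples}

Theorem \ref{thm:A} answers \cite[Question 7.3]{HK} in the negative, since the ring proposed there has minimum period $16$. We close with examples showing that neither the conclusion of Theorem \ref{thm:A} nor the hypothesis of Theorem \ref{thm:B} can be improved.

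\begin{example}
Every period allowed by Theorem \ref{thm:A} occurs. For $p = 2$, take the infinite real, complex, and quaternionic projective spaces. For odd $p$ and $\lambda \mid p-1$, the classifying space of $C \rtimes W$, with $W \subseteq \Z_p^\times$ of order $\lambda$, has cohomology $\Lambda(st^{\lambda-1}) \otimes \Z_p[t^\lambda]$ and minimum period $2\lambda$. For classifying spaces of finite groups, the bound in Theorem \ref{thm:A} goes back to Swan \cite{Swan60}.
\end{example}

\begin{example}
For odd $p$, the $3$-connected cover of $S^3$ has cohomology $\Z_p[x] \otimes \Lambda(\beta x)$ with $|x| = 2p$. For $p = 2$, Aguad\'e, Broto, and Notbohm \cite{ABN97} constructed a space with cohomology $\Z_2[x] \otimes \Lambda(\Sq^1 x)$ and $|x| = 8$. Put $k = |x|$. In both cases, multiplication by $x$ is an isomorphism $H^i \to H^{i+k}$ for every $i \geq 0$ except $i = 1$. However, $x$ is not nilpotent and $H^d = 0$, so the conclusion of Theorem \ref{thm:B} fails. The exceptional degree $k+1$ is the smallest degree in which \eqref{eqn:vanishing} is used in the proof of Lemma \ref{lem:main}.
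\end{example}

\end{document}
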